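\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\step}[2]{\smallskip\noindent{\it \underline{Step #1:} #2.}}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
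\numberwithin{equation}{section}

\begin{document}

\title[Entropic regularization of the Monge problem: selection and its failure]{The entropic regularization of the Monge problem \\ in higher dimension: selection and its failure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the entropic regularization of optimal transport with distance cost on a Riemannian manifold of dimension at least~$2$, for marginals with disjoint compact supports. If both marginals are absolutely continuous, one explicit optimal plan is selected, with no assumption on the densities. The same plan is selected when the marginal constraints only hold up to an error which vanishes in total variation, however slowly. Without absolute continuity there may be no limit at all, already in the Euclidean plane.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu,\nu$ be two probability measures on $\R^d$, or on a Riemannian manifold, and let $c$ be the distance. For $\eps>0$, let $\gamma_\eps$ be the minimizer of
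\begin{equation}\label{Jeps}
J_\eps:\gamma\mapsto\iint c\dx\gamma+\eps\Ent(\gamma|\mu\otimes\nu)
\end{equation}
on the set $\Pi(\mu,\nu)$ of measures with marginals $\mu$ and $\nu$, where $\Ent$ is the relative entropy. We want to know whether $\gamma_\eps$ has a limit as $\eps\to0$, and to identify it. \medskip

For $\eps=0$, this is Kantorovich's form of the Monge problem. Its optimal plans move the mass along a family of segments, the {\it transport rays}, and any forward rearrangement inside the rays is again optimal \cite{EG,CFM,Amb,FM}. Uniqueness therefore fails badly. The regularized problem has a single solution, which is computed in practice by Sinkhorn's algorithm \cite{Cut}. The cluster points of $(\gamma_\eps)_\eps$ are optimal plans \cite{Leo,CDPS}, but this does not say that there is only one of them. \smallskip

On the real line, Di Marino and Louet \cite{DL} proved under integrability assumptions that the most diffuse optimal plan is selected, and they raised the question of higher dimension. Ley \cite{Ley} treated further one-dimensional cases. In $\R^d$, Nutz and Zhong \cite{NZ} discovered that the limit is not the most diffuse plan: on each ray, it solves an entropic problem with the cost $-\frac{d-1}{2}\log|x-y|$. They prove this for non-overlapping marginals by variational convergence, together with a second-order expansion of $\min J_\eps$. Aryan and Ghosal \cite{AG} studied the same question for smooth positive densities with disjoint supports, and $\Gamma$-expansions for smooth costs are given in \cite{NPPT}. These arguments use regularity or integrability of the densities. In the opposite direction, Gwozdz \cite{Gw} built a Lipschitz cost on a compact metric space for which the entropic minimizers do not converge. \medskip

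This leaves the following question: {\it For Monge's own cost, does the regularization always select a plan, and if not, what does selection depend on?} We answer it for marginals with disjoint compact supports. Our results are the following:
\begin{itemize}
\item Selection holds for {\it all} absolutely continuous marginals, on every complete Riemannian manifold (Theorem~\ref{main}). The densities may be unbounded, nowhere continuous and of infinite entropy. On each maximal interval of a ray across which mass is moved, the limit has the form
$$a(s)\,b(t)\,\sqrt{\cJ(s,t)}\;\ind_{s<t}\;\mu_R(\mathrm ds)\,\nu_R(\mathrm dt).$$
Here $\mu_R,\nu_R$ are the conditional measures on the ray, and $\cJ$ is the Jacobian of geodesic polar coordinates. In $\R^d$ we have $\cJ=(t-s)^{d-1}$, and this is the plan of \cite{NZ}.
\item Selection is stable. Any sequence of measures $e^{-c/\eps_n}a_n\otimes b_n$, with $\eps_n\to0$, whose marginals tend to $\mu,\nu$ in total variation has this same limit. No relation between $\eps_n$ and the marginal error is needed. An error of size $\delta\gg\eps$ may change the transport cost by an amount of order $\delta$, whereas the selection is decided at order $\eps$, so this is not visible from an expansion of $J_\eps$. It follows that Sinkhorn's algorithm computes the selected plan after any number of steps $j\gg1/\eps$ (Corollary~\ref{coro}).
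\item Selection fails in general. In every dimension $d\ge2$ there is a measure $\mu$ on $\R^d$, with a translate $\nu$, such that $\gamma_\eps$ has no limit (Theorem~\ref{counter}). One can require $\mu(B_r)\le C\,h(r)\,r^d$ for all balls, where $h(r)\to\infty$ as slowly as we wish when $r\to0$. Thus no dimension condition can replace absolute continuity.
\end{itemize}
We do not treat overlapping supports. \smallskip

The proof of Theorem~\ref{main} never evaluates the entropy. It starts from the formula expressing the Hessian of an entropic potential as a covariance (see for instance \cite{CP}) and from an integration by parts in the spirit of Stein's characterization of the Gaussian \cite{St}. When these are tested against the Jacobi fields of the family of rays, a certain square turns out to have zero expectation. This forces the transversal fluctuations to be Gaussian, and the limit can then be identified one geodesic at a time. The counterexample alternates between two behaviors at well separated scales, as Chazottes and Hochman \cite{CH} did for Gibbs measures on shift spaces.

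\section{Notation and preliminary results}

Until Section~\ref{SecCounter}, $M$ is a smooth, complete, connected Riemannian manifold without boundary, of dimension $d\ge2$. We write $c$ for its distance and $\mathrm dx$ for its volume, and we set $\alpha=(d-1)/2$. The probability measures $\mu=p\dx x$ and $\nu=q\dx y$ have disjoint compact supports $X$ and $Y$, outside which the Borel functions $p$ and $q$ vanish. We put $r_0=c(X,Y)>0$ and fix disjoint compact neighborhoods $X',Y'$ of $X,Y$.

We recall some standard facts on the distance (see for instance \cite{CMS}). Away from the diagonal, $c(\cdot,y)$ is locally semiconcave, locally uniformly in $y$. Let $\cO$ be the open set of pairs $(x,y)$ such that $y\ne x$ is not in the cut locus of $x$. Its sections have full measure, and $c$ is smooth on it. For $(x,y)\in\cO$ we write
$$r=c(x,y),\quad e_x=-\nabla_xc,\quad e_y=\nabla_yc,\quad x_\sigma=\exp_x(\sigma e_x),\quad y_\tau=\exp_y(\tau e_y),$$
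$$C_x=\nabla^2_xc,\qquad C_y=\nabla^2_yc,\qquad B=\nabla_ye_x:T_yM\to T_xM.$$
We have $C_xe_x=0$, $C_ye_y=0$ and $Be_y=0$. Moreover $B$ restricts to an isomorphism $e_y^\perp\to e_x^\perp$, whose inverse $B^{-1}$ is the differential of $e\mapsto\exp_x(re)$ on the unit sphere. The symmetric function
$$\cJ(x,y)=|\det B^{-1}|$$
is therefore the Jacobian of polar coordinates: $\mathrm dy=\cJ\dx r\dx e$. It equals $r^{d-1}$, $\sin^{d-1}r$ and $\sinh^{d-1}r$ in the three model spaces. If a normal Jacobi field along the geodesic from $x$ to $y$ takes the values $w_x,w_y$ at the ends, its derivatives there are
\begin{equation}\label{jacobi}
w_x'=Bw_y-C_xw_x,\qquad w_y'=C_yw_y-B^\top w_x .
\end{equation}

\begin{definition}
An {\em $\eps$-Gibbs plan} is a finite measure on $M\times M$ of the form $e^{-c/\eps}\,a\otimes b$, where $a,b$ are $\sigma$-finite positive measures on $M$.
\end{definition}

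The minimizer $\gamma_\eps$ is the only $\eps$-Gibbs plan in $\Pi(\mu,\nu)$; see \cite{Nutz}. Sinkhorn's algorithm starts from $e^{-c/\eps}\mu\otimes\nu$ and multiplies alternately by a function of $x$ and a function of $y$ to fit one marginal. All its iterates are thus $\eps$-Gibbs plans.

\begin{lemma}\label{potentials}
Let $\tilde\gamma$ be an $\eps$-Gibbs plan of mass $1$ on $X\times Y$, with marginals $\tilde p\dx x$ and $\tilde q\dx y$. There are $1$-Lipschitz functions $f,g$ on $M$ such that $W=e^{(f(x)+g(y)-c(x,y))/\eps}$ satisfies
$$\tilde\gamma=W\tilde p\tilde q\dx x\dx y,\qquad\int W(x,y)\tilde q(y)\dx y=\int W(x,y)\tilde p(x)\dx x=1\quad\text{for all }x,y\in M.$$
Outside $Y$, the function $f$ is locally semiconcave, with constants independent of $\eps$ and $\tilde\gamma$. Set
\begin{equation}\label{scores}
\xi=\frac{\nabla f(x)+e_x}{\sqrt\eps}=\sqrt\eps\,\nabla_x\log W,\qquad\eta=\frac{\nabla g(y)-e_y}{\sqrt\eps}=\sqrt\eps\,\nabla_y\log W.
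\end{equation}
If $\hat C(x,y)$ is a continuous field of quadratic forms with $\hat C\ge C_x$ on an open set of points $x\notin Y$ and for $y\in Y$, then on this open set, in the sense of distributions,
\begin{equation}\label{hess}
D^2f\le\int(\hat C-\xi\otimes\xi)\,W\tilde q\dx y .
\end{equation}
The symmetric statements hold for $g$ and $\eta$.
\end{lemma}

\begin{proof}
The measures $a,b$ are equivalent to the marginals, and they are finite since $c$ is bounded on $X\times Y$. Define $e^{-f(x)/\eps}=\int e^{-c(x,y)/\eps}\dx b(y)$, and $g$ in the same way. Then $a=e^{f/\eps}\tilde p\dx x$ and $b=e^{g/\eps}\tilde q\dx y$, which gives the identities for $W$. The function $f$ inherits the Lipschitz constant of the functions $c(\cdot,y)$. By H\"older's inequality it also inherits their semiconcavity constant in any chart. Differentiating gives $\nabla f=-\int e_xW\tilde q\dx y$.

Each function $e^{-c(\cdot,y)/\eps}$ is semiconvex. Its distributional Hessian therefore dominates its pointwise Hessian, hence also $e^{-c/\eps}(\eps^{-2}e_x\otimes e_x-\eps^{-1}\hat C)$. Integrating against $b$ and taking the logarithm, we get \eqref{hess} for the absolutely continuous part of $D^2f$. The singular part is nonpositive by semiconcavity.
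\end{proof}

\section{Structure of the transport rays}

\subsection{Rays and their Jacobi fields}
We fix a Kantorovich potential $u$. This is a $1$-Lipschitz function on $M$ such that $u(y)-u(x)=c(x,y)$ on the support of every optimal plan. A {\it ray} is a unit speed geodesic $R$, defined on a maximal open interval, such that $u(R(s))=s$. Rays are minimizing, so two distinct points of a ray form a pair in $\cO$. We identify a ray with its parameter interval, and we call $T$ the union of all rays. The following facts are known; see \cite{FM} and \cite[Chapters~2 and~3]{Kl}.
\begin{enumerate}[label=(R\arabic*)]
\item The function $u$ is differentiable on $T$ and $\nabla u(R(s))=R'(s)$. In particular, the rays are disjoint.
\item The endpoints of the rays form a negligible set.
\item The set $T$ is a countable union of Borel sets, on each of which $u$ and $\nabla u$ coincide with a $C^{1,1}$ function and its gradient.
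\end{enumerate}
By (R3), $\nabla u$ has a symmetric approximate differential $H(x)$ at almost every $x\in T$, and $H\nabla u=0$. Since $X\cap Y=\emptyset$, (R2) shows that every optimal plan is concentrated on pairs $(R(s),R(t))$ with $s<t$. So $\mu$ and $\nu$ induce the same measure $m$ on the set of rays, and we write $\mu_R,\nu_R$ for their conditional measures.

\begin{proposition}\label{rays}
There is a Borel set $T_0$ of full measure in $T$ with the following properties. Each ray $R$ meeting $T_0$ carries an invertible Jacobi tensor $A(s):\R^{d-1}\to R'(s)^\perp$, depending measurably on $R$, such that $A'(s)=H(R(s))A(s)$ whenever $R(s)\in T_0$. Put
$$J=|\det A|,\qquad S_{s,t}=\int_s^t(A^\top A)^{-1}.$$
For $x=R(s)$ and $y=R(t)$ with $s<t$, we have $\det S_{s,t}=\cJ(x,y)/(J(s)J(t))$ and
\begin{equation}\label{riccati}
S_{s,t}^{-1}=A(s)^\top BA(t)=A(s)^\top\big(C_x+H(x)\big)A(s)=A(t)^\top\big(C_y-H(y)\big)A(t),
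\end{equation}
where the last two expressions require $x\in T_0$ and $y\in T_0$ respectively. Moreover, $A$ can be normalized so that, for $m$-a.e.\ $R$ and for every Borel $\phi\ge0$,
\begin{equation}\label{disint}
\mu_R=pJ\dx s,\qquad\nu_R=qJ\dx t,\qquad\iint\phi J\dx s\dx m\le\int_M\phi\dx x.
\end{equation}
\end{proposition}

\begin{proof}
\step{I}{the Jacobi tensor} Let $E_\tau(x)=\exp_x(\tau\nabla u(x))$, defined on the set $T_\tau$ of points whose ray contains the parameter $u(x)+\tau$. This is a bijection onto $T_{-\tau}$, with inverse $E_{-\tau}$. By (R3) both maps are Lipschitz on countably many pieces, so they preserve negligible sets. Let $A_x$ be the Jacobi tensor on $\nabla u(x)^\perp$ with $A_x(0)=\mathrm{Id}$ and $A_x'(0)=H(x)$. The approximate differential of $E_\tau$ equals $A_x(\tau)$ on $\nabla u(x)^\perp$ and sends $\nabla u(x)$ to $\nabla u(E_\tau x)$. Differentiating the identity $\nabla u\circ E_\tau=\partial_\tau E_\tau$, we get
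$$H(E_\tau x)A_x(\tau)=A_x'(\tau)\qquad\text{for a.e.\ }x\in T_\tau.$$
By Fubini's theorem, almost every $x\in T$ satisfies this for almost every admissible $\tau$. We let $T_0$ be a Borel set of full measure of such points. We also ask each of them to be a density point of a set from (R3), at which the corresponding $C^{1,1}$ function is twice differentiable.

Let $x\in T_0$, and let $y=E_\tau x$ and $y'$ follow $x$ on its ray, in this order. The function $u(y')-c(\cdot,y')$ touches $u$ from below at $x$, so $H(x)+C_x(x,y')\ge0$. The triangle inequality gives $C_x(x,y)\ge C_x(x,y')$. This inequality is strict on $e_x^\perp$: otherwise, by \eqref{jacobi}, a nonzero Jacobi field would vanish at both $y$ and $y'$. Hence $H(x)+C_x(x,y)=BA_x(\tau)$ is invertible on $e_x^\perp$, and so is $A_x(\tau)$. The case $\tau<0$ is symmetric.

The tensors attached to two points of $T_0$ on the same ray have the same $A'A^{-1}$ almost everywhere. They therefore differ by a constant factor, and we fix $A$ by a measurable choice of this factor.

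\step{II}{the identities} Since $A^\top A'$ is symmetric, $\tau\mapsto A(\tau)S_{s,\tau}A(s)^\top$ is a Jacobi tensor. It vanishes at $s$, where its derivative is the identity, so its value at $t$ is $B^{-1}$. This gives the determinant and the first equality in \eqref{riccati}. The other two follow from \eqref{jacobi}.

\step{III}{the disintegration} The Jacobian of $E_\tau$ is $J(s+\tau)/J(s)$. Integrating the area formula in $\tau$, we obtain for Borel $\phi,\psi\ge0$
$$\int_T\frac{\psi}{J}(x)\Big(\int_{R(x)}\phi J\dx t\Big)\mathrm dx=\int_T\phi(y)\Big(\int_{R(y)}\psi\dx s\Big)\mathrm dy,$$
where $R(x)$ is the ray through $x$. Choose $\psi$ with integral $1$ on each ray. Then the volume on $T$ is a superposition of the measures $J\dx t$. In particular $0<\int pJ\dx s=\int qJ\dx t<\infty$ for $m$-a.e.\ ray. Multiplying $A$ by a constant on each ray so that these integrals equal $1$, we get \eqref{disint}.
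\end{proof}

\subsection{The candidate plan}
For a ray $R$, we write $\cJ(s,t)=\cJ(R(s),R(t))$ and
$$\cF_R(\tau)=\mu_R((-\infty,\tau])-\nu_R((-\infty,\tau]).$$
The function $\cF_R$ is continuous. It is nonnegative, since it is the mass that any optimal plan moves across $\tau$. Let $I$ be a connected component of $\{\cF_R>0\}$. We look for a plan between $\mu_R|_I$ and $\nu_R|_I$ of the form
\begin{equation}\label{form}
a(s)\,b(t)\,\sqrt{\cJ(s,t)}\;\ind_{s<t}\;\mu_R(\mathrm ds)\,\nu_R(\mathrm dt),\qquad a,b:I\to(0,\infty).
\end{equation}
For the kernel $\ind_{s<t}$, such plans are built in \cite[Section~5]{DL}. Here existence will come out of the convergence proof, and uniqueness follows from a classical monotonicity argument.

\begin{lemma}\label{unique}
There is at most one plan of the form \eqref{form} in $\Pi(\mu_R|_I,\nu_R|_I)$.
\end{lemma}

\begin{proof}
Two such plans satisfy $\pi'=e^{\phi(s)-\psi(t)}\pi$ for some functions $\phi,\psi$. As they have the same marginals,
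$$\int\big(\arctan\phi(s)-\arctan\psi(t)\big)\big(e^{\phi(s)-\psi(t)}-1\big)\dx\pi=0.$$
The integrand is positive unless $\phi(s)=\psi(t)$, so $\pi'=\pi$.
\end{proof}

\section{Convergence result}

\subsection{Statement of the main theorem}

\begin{theorem}\label{main}
Let $\mu,\nu$ be absolutely continuous probability measures on $M$ with disjoint compact supports.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item For $m$-a.e.\ ray $R$ and every component $I$ of $\{\cF_R>0\}$, there is a unique plan $\pi_{R,I}\in\Pi(\mu_R|_I,\nu_R|_I)$ of the form \eqref{form}. The measure
$$\gamma_0=\int\sum_I\pi_{R,I}\dx m(R)$$
is an optimal plan from $\mu$ to $\nu$.
\item Let $\eps_n\to0$, and let $\gamma_n$ be $\eps_n$-Gibbs plans whose marginals converge to $\mu$ and $\nu$ in total variation. Then $\gamma_n$ converges narrowly to $\gamma_0$.
\end{enumerate}
In particular $\gamma_\eps\to\gamma_0$ as $\eps\to0$, and $\gamma_0$ does not depend on the choice of $u$.
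\end{theorem}

For fixed $\eps$, stability in total variation was studied in \cite{NW}. The point of (b) is that it holds jointly with the limit $\eps\to0$. It has two direct consequences.

\begin{corollary}\label{coro}
Under the assumptions of Theorem~\ref{main}:
\begin{enumerate}[label={\normalfont(\alph*)}]
\item if $\eps_n\to0$ and $j_n\eps_n\to\infty$, the $j_n$-th Sinkhorn iterate for the parameter $\eps_n$ converges to $\gamma_0$;
\item among the pairs $(\mu,\nu)$ satisfying these assumptions, the map $(\mu,\nu)\mapsto\gamma_0$ is continuous from total variation to the narrow topology.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\gamma^{(0)}$ be the normalization of $e^{-c/\eps}\mu\otimes\nu$. After $j$ steps, the entropy of the marginals relative to $\mu$ and $\nu$ is at most a constant times $\Ent(\gamma_\eps|\gamma^{(0)})/j$; see \cite{Leg}. Moreover $\Ent(\gamma_\eps|\gamma^{(0)})\le\Ent(\mu\otimes\nu|\gamma^{(0)})\le\diam(X\cup Y)/\eps$. Pinsker's inequality and Theorem~\ref{main}(b) give (a).

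For (b), let $(\mu_n,\nu_n)\to(\mu,\nu)$. Choose $\eps_n<1/n$ such that the entropic plan of $(\mu_n,\nu_n)$ is within $1/n$ of its own limit, in a metric for narrow convergence. Then apply Theorem~\ref{main}(b) to these plans.
\end{proof}

The rest of this section is the proof of Theorem~\ref{main}. We take a sequence $(\gamma_n)_n$ as in (b), for instance $\gamma_n=\gamma_{\eps_n}$, and we pass to subsequences freely. By Lemma~\ref{unique}, it is enough to show that the limit is a sum of plans \eqref{form} on almost every ray. We write $\eps$ for $\eps_n$.

\subsection{Compactness}

\step{I}{reduction} Restrict $\gamma_n$ to the product of two subsets of $X$ and $Y$ which have full measure for $\mu$ and $\nu$ and carry no singular part of its marginals. Then normalize its mass. The result is still a Gibbs plan, and the change tends to $0$ in total variation. We may thus assume that $\gamma_n$ is a probability measure on $X\times Y$, with marginals $\mu_n=p_n\dx x$ and $\nu_n=q_n\dx y$, where $p_n\to p$ and $q_n\to q$ in $L^1$. Let $f_n,g_n,W_n$ be given by Lemma~\ref{potentials}. After adding opposite constants to $f_n$ and $g_n$, we may assume that $f_n\to f_\infty$ and $g_n\to g_\infty$ locally uniformly. We may also assume that $\gamma_n\to\gamma$ narrowly.

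\step{II}{the limit potentials} The identities for $W_n$ and the Lipschitz bounds give $f_\infty+g_\infty\le c$ on $M\times Y$ and on $X\times M$. Since $\gamma_n(\{f_n+g_n-c<-\delta\})\le e^{-\delta/\eps}$, equality holds on the support of $\gamma$. So $\gamma$ is optimal, and $\gamma$-almost every pair is of the form $(x,y)=(R(s),R(t))\in T_0\times T_0$ with $s<t$. From now on, $R,s,t$ denote these functions of $(x,y)$.

Differentiating at the contact points gives $\nabla f_\infty=-\nabla u$ $\mu$-a.e.\ and $\nabla g_\infty=\nabla u$ $\nu$-a.e. By semiconcavity, $\nabla f_n\to\nabla f_\infty$ almost everywhere outside $Y$. The absolutely continuous part $\nabla^2f_\infty$ of $D^2f_\infty$ is the approximate differential of $\nabla f_\infty$ \cite[Theorem~3.83]{AFP}, and the same holds for $g_\infty$. Therefore
\begin{equation}\label{limhess}
\nabla^2f_\infty=-H\quad\mu\text{-a.e.},\qquad\nabla^2g_\infty=H\quad\nu\text{-a.e.}
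\end{equation}

\step{III}{the enlarged limit} To almost every pair $(x,y)\in\cO$ we attach the {\it state} $\omega=(x,y,\xi,\eta,\Lambda,F,G)$. Here $\xi,\eta$ are given by \eqref{scores}, and
$$\Lambda=\log\big(\eps^\alpha W_n(x,y)\big),\qquad F(\sigma)=\frac{f_n(x_\sigma)-f_n(x)+\sigma}{\eps},\qquad G(\tau)=\frac{g_n(y_\tau)-g_n(y)-\tau}{\eps}.$$
The function $F$ is nondecreasing and $G$ is nonincreasing. As long as the geodesic from $x_\sigma$ to $y_\tau$ is minimizing and $\sigma<r+\tau$,
\begin{equation}\label{profile}
\eps^\alpha W_n(x_\sigma,y_\tau)=e^{\Lambda+F(\sigma)+G(\tau)} .
\end{equation}
We let $\xi,\eta$ range over the one-point compactifications of the tangent spaces, and $\Lambda$ over $[-\infty,\infty]$. We let $F$ and $-G$ range over the nondecreasing functions $\R\to[-\infty,\infty]$ which are nonpositive on $(-\infty,0)$ and nonnegative on $(0,\infty)$, with convergence at continuity points. By Helly's theorem, the space of states is then locally compact, with compact fibers over $\cO$.

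Let $\Gamma_n,\Gamma^1_n,\Gamma^2_n$ be the images in this space of
$$\gamma_n,\qquad W_n\,q_n(y)\dx x\dx y,\qquad W_n\,p_n(x)\dx x\dx y .$$
The $x$-marginal of $\Gamma^1_n$ and the $y$-marginal of $\Gamma^2_n$ are exactly the volume. We may therefore assume that the three sequences converge vaguely to $\Gamma,\Gamma^1,\Gamma^2$. As $\gamma(\cO)=1$, the measure $\Gamma$ is a probability and $\Gamma_n\to\Gamma$ narrowly. As $p_n\to p$ and $q_n\to q$ in $L^1$,
\begin{equation}\label{three}
\Gamma=p(x)\,\Gamma^1=q(y)\,\Gamma^2 .
\end{equation}
Expectations $\E$ will refer to $\Gamma$. Finally, testing the trace of \eqref{hess} against a cutoff function, and doing the same for $g_n$, we get
\begin{equation}\label{L2}
\sup_n\Big(\int_{x\in X'}|\xi|^2\dx\Gamma^1_n+\int_{y\in Y'}|\eta|^2\dx\Gamma^2_n\Big)<\infty .
\end{equation}
In particular, $\xi$ and $\eta$ are finite $\Gamma$-almost surely. \smallskip

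The next lemma describes what happens when one end of the pair slides along the geodesic.

\begin{lemma}\label{slide}
The following holds, as well as the symmetric statement for $G$.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $\Gamma$-almost surely, $F$ is continuous at $0$, $F(0)=0$, and $F<+\infty$ on $(-\infty,r)$.
\item On the event $\{\Lambda\in\R\}$, and conditionally on $D=\big(y,e_y,\eta,G,\Lambda+F(r-\cdot)\big)$, the distance $r$ has a density proportional to
$$n_D(\rho)=p(x_{r-\rho})\,e^{\Lambda+F(r-\rho)}\,\cJ(x_{r-\rho},y),$$
where $\rho$ ranges from $0$ to the cut distance of $y$ in the direction $-e_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the variable $\xi$. If $F(\sigma)$ is finite, let $\theta_\sigma\omega$ be the state obtained by replacing $(x,\Lambda,F)$ with $(x_\sigma,\Lambda+F(\sigma),F(\sigma+\cdot)-F(\sigma))$. Let $\Theta$ be continuous with compact support in $\{(\omega,\tau):0<\tau<r\}$. Use polar coordinates centered at $y$, the identity \eqref{profile}, and the change of variable $r\mapsto r+\tau$. This gives
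\begin{equation}\label{mecke}
\iint_{\tau>0}\Theta(\theta_{-\tau}\omega,\tau)\,e^{F(-\tau)}\frac{\cJ(x_{-\tau},y)}{\cJ(x,y)}\dx\tau\dx\Gamma^1_n=\iint\Theta(\omega,\tau)\dx\tau\dx\Gamma^1_n .
\end{equation}
The left integrand is understood as $0$ if $F(-\tau)=-\infty$ or if $r+\tau$ reaches the cut distance. We have $e^{F(-\tau)}\le1$, and monotone functions have countably many discontinuities. By dominated convergence, the inner integral on the left is a continuous, compactly supported function of $\omega$. Hence \eqref{mecke} holds for $\Gamma^1$, and then for every Borel $\Theta\ge0$ vanishing outside $\{0<\tau<r\}$.

It follows that, for $\Gamma^1\otimes\mathrm d\tau$-almost every $(\omega,\tau)$ with $0<\tau<r$, we have $\omega=\theta_{-\tau}\omega'$, where the profile of $\omega'$ is finite and continuous at $-\tau$. The profile of $\omega$ is then continuous at $0$, vanishes there, and is finite on $[0,\tau)$. This proves (a).

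The variable $D$ is unchanged by sliding, and $n_D(r)=p(x)e^\Lambda\cJ(x,y)$ by (a). Apply \eqref{mecke} to $\Theta=\Theta_0(D,r-\tau,r)\,n_D(r-\tau)\,p(x)\ind_{\Lambda\in\R}$, with $\Theta_0\ge0$ Borel. By \eqref{three}, we obtain on $\{\Lambda\in\R\}$
$$\E\int_{\rho>r}\Theta_0(D,r,\rho)\,n_D(\rho)\dx\rho=\E\int_{\rho<r}\Theta_0(D,\rho,r)\,n_D(\rho)\dx\rho .$$
So the product of the conditional law of $r$ with $n_D\dx\rho$ is a symmetric measure. The function $n_D$ is finite by (a), and it is not almost everywhere zero by (a) and \eqref{disint}. The two factors are therefore proportional.
\end{proof}

\subsection{The transversal fluctuations}
Let $\fn_{s,t}$ be the centered Gaussian density on $\R^{d-1}$ with covariance $S_{s,t}^{-1}$. By Proposition~\ref{rays},
\begin{equation}\label{gauss}
\fn_{s,t}(\zeta)=(2\pi)^{-\alpha}\Big(\frac{\cJ(s,t)}{J(s)J(t)}\Big)^{1/2}\exp\Big(-\frac12\,\zeta\cdot S_{s,t}\zeta\Big).
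\end{equation}
The following rigidity statement is the heart of the proof.

\begin{proposition}\label{rigid}
$\Gamma$-almost surely, we have $\xi\perp e_x$, $\eta\perp e_y$ and
$$A(s)^\top\xi=-A(t)^\top\eta=:\zeta .$$
Conditionally on $(x,y)$, the vector $\zeta$ has density $\fn_{s,t}$.
\end{proposition}

\begin{proof}
\step{I}{the two variances} Choose a constant $C_0$ such that $C_x\le C_0\mathrm{Id}$ for $x\in X'$ and $y\in Y$, and let $\psi\in C_c(\cO;[0,1])$. We use \eqref{hess} with $\hat C=\psi C_x+(1-\psi)C_0\mathrm{Id}$ and let $n\to\infty$. By Fatou's lemma, in the interior of $X'$, the $x$-marginal of $\xi\otimes\xi\,\Gamma^1$ is at most
$$\big(\text{the $x$-marginal of }\psi\,(C_x-C_0\mathrm{Id})\,\Gamma^1\big)+C_0\mathrm{Id}\dx x-D^2f_\infty .$$
All these measures except the last one are absolutely continuous, so we may replace $D^2f_\infty$ by its absolutely continuous part. We then use \eqref{limhess} and \eqref{three}, and let $\psi\uparrow1$. Together with the symmetric argument, this gives
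\begin{equation}\label{var}
\E[\xi\otimes\xi\,|\,x]\le\E[C_x\,|\,x]+H(x),\qquad\E[\eta\otimes\eta\,|\,y]\le\E[C_y\,|\,y]-H(y).
\end{equation}
The right-hand sides vanish on $\nabla u$, so $\xi\perp e_x$ and $\eta\perp e_y$.

\step{II}{the correlation} Let $V(x,y)\in T_yM$ be smooth, with compact support in $\cO\cap(M\times Y')$, and let $\vartheta\in C^1_c(TM)$. We have $\sqrt\eps\,\nabla_yW_n=\eta W_n$ and $\sqrt\eps\,\nabla_y\xi=B$. An integration by parts in $y$ gives
$$\int\big(\vartheta(\xi)\,\eta\cdot V+\nabla\vartheta(\xi)\cdot BV\big)\dx\Gamma^2_n=-\sqrt\eps\int\vartheta(\xi)\operatorname{div}_yV\dx\Gamma^2_n\longrightarrow0,$$
where $\nabla\vartheta$ is the gradient in the fiber. By \eqref{L2}, $\eta$ is uniformly integrable, so the left-hand side passes to the limit. The measures $\Gamma$ and $\Gamma^2$ have the same conditional laws given $(x,y)$. Hence, almost surely and for all $\vartheta$,
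\begin{equation}\label{stein}
\E\big[\vartheta(\xi)\,\eta+B^\top\nabla\vartheta(\xi)\,\big|\,x,y\big]=0 .
\end{equation}
By \eqref{var} the conditional second moments are finite, so \eqref{stein} extends to linear functions $\vartheta$. With \eqref{riccati}, we get
$$\E\big[A(s)^\top\xi\cdot A(t)^\top\eta\,\big|\,x,y\big]=-\tr\big(A(s)^\top BA(t)\big)=-\tr S_{s,t}^{-1}.$$

\step{III}{a vanishing square} By \eqref{var} and \eqref{riccati},
$$\E\big[|A(s)^\top\xi|^2\,\big|\,x\big]\le\E\big[\tr S_{s,t}^{-1}\,\big|\,x\big],\qquad\E\big[|A(t)^\top\eta|^2\,\big|\,y\big]\le\E\big[\tr S_{s,t}^{-1}\,\big|\,y\big].$$
On a fixed ray, $\tr S_{s,t}^{-1}$ is bounded, because $t-s\ge r_0$ and $A$ is bounded on bounded intervals. The ray is a function of $x$ and also a function of $y$. We may therefore condition all three relations on $R$ and add them:
$$\E\big[|A(s)^\top\xi+A(t)^\top\eta|^2\,\big|\,R\big]\le(1+1-2)\,\E\big[\tr S_{s,t}^{-1}\,\big|\,R\big]=0 .$$
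Let $\Sigma$ be the restriction of $C_x+H(x)$ to $e_x^\perp$. By \eqref{riccati}, the identity just proved can be written
\begin{equation}\label{linear}
B^{-\top}\eta=-\Sigma^{-1}\xi .
\end{equation}
Then \eqref{stein} says that the conditional law of $\xi$ on $e_x^\perp$, divided by the Gaussian density of covariance $\Sigma$, has zero distributional gradient. So this law is that Gaussian, and $\zeta$ has covariance $A(s)^\top\Sigma A(s)=S_{s,t}^{-1}$.
\end{proof}

\subsection{The marginal constraints on one geodesic}
To a state $\omega$ we attach the following kernel on its ray:
\begin{equation}\label{kernel}
k_\omega(s',t')=e^{\Lambda+F(s'-s)+G(t'-t)}\,\frac{\cJ(s',t')}{J(s')J(t')\,\fn_{s',t'}(\zeta)}\;\ind_{s'<t'} .
\end{equation}
We set it to $0$ when one of the three terms in the exponent is infinite. We have $S_{s',t'}=S_{s_0,t'}-S_{s_0,s'}$ for any $s_0$. By \eqref{gauss}, $k_\omega$ is thus of the form $a(s')b(t')\sqrt{\cJ(s',t')}\,\ind_{s'<t'}$. We now show that it satisfies the marginal constraints at the sampled points.

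\begin{proposition}\label{rows}
$\Gamma$-almost surely, $\Lambda$ is finite and
$$\int k_\omega(s,t')\dx\nu_R(t')=\int k_\omega(s',t)\dx\mu_R(s')=1 .$$
\end{proposition}

\begin{proof}
By symmetry, it is enough to treat the first integral. The idea is that, for fixed $x$, the density $W_n$ is almost Gaussian in the direction of $y$. The total mass sent from $x$ can then be read on a single geodesic.

\step{I}{localization} Fix a small $\delta>0$. For $x\in T_0$, write $v=\nabla u(x)$ and $z_\rho=\exp_x(\rho v)$, and let $P$ be the projection onto $v^\perp$. Let $L(x)$ be the length of the part of the ray after $x$, truncated at $1+\diam(X\cup Y)$. By the theorems of Lusin and Egorov, there is a compact set $K\subset X\cap T_0$ with $\mu(K)>1-\delta$, on which $v,H,L$ are continuous and $\nabla f_n\to-v$ uniformly. Since $p_n\to p$ in $L^1$, we have $\ind_K(x)\Gamma_n\to\ind_K(x)\Gamma$ narrowly. Choose $\delta'\in(0,\delta)$ such that
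$$\Omega_\delta=\{x\in K,\ r<L(x)-\delta'\}$$
has probability larger than $1-2\delta$ under $\Gamma$, and put $Q(x)=[r_0/2,L(x)-\delta']$.

On the compact set $\{x\in K,\ \rho\in Q(x)\}$, the form $\Sigma_{x,\rho}=C_x(x,z_\rho)+H(x)$ on $v^\perp$ is continuous, and it is positive definite by \eqref{riccati}. Let $\fg=\fg_{x,\rho}$ be the centered Gaussian density with this covariance. Choose $N$ such that all these densities give mass at least $1-\delta$ to the ball $B_N\subset v^\perp$, and such that $\Gamma(|\xi|<N)>1-\delta$. Then the set
$$\cU_n=\{(x,y):\ x\in K,\ r\in Q(x),\ e_x\cdot v>0,\ |P\xi|\le N\}$$
satisfies $\gamma_n(\cU_n)\ge1-3\delta$ for large $n$.

Finally, given $\kappa>0$, take a continuous $\phi\ge0$, supported in the interior of $Y'$, with
$$\|\phi-q\|_{L^1}+\|(\phi-q)_+\|_{L^2}\le\kappa .$$
We write $\phi_0(x,\rho)=\phi(z_\rho)$. Below, $C$ may depend on the choices made for $\delta$, but not on $\phi$ or $n$. The constant in $O(\delta)$ is numerical, and $o(1)$ refers to $n\to\infty$.

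\step{II}{a local limit theorem} We use the coordinates $(x,\rho,w)=(x,r,P\xi)$ on $\cU_n$. Thus $y=\exp_x(\rho e)$, where $e$ is the unit vector with $e\cdot v>0$ and $Pe=-P\nabla f_n(x)+\sqrt\eps\,w$. Uniformly on $\cU_n$, we have $e\to v$ and $\partial_we=\sqrt\eps\,(P+o(1))$. In particular, for large $n$ these coordinates cover all of $\{x\in K,\ \rho\in Q(x),\ w\in B_N\}$. Put
$$\mathrm d\lambda=p_n(x)\dx x\dx\rho\dx w,\qquad h(x,\rho,w)=\frac{\eps^\alpha W_n(x,y)\,\cJ(x,z_\rho)}{\fg_{x,\rho}(w)} .$$
On $\cU_n$ we then have $\Gamma^2_n=(1+o(1))\,h\fg\,\lambda$, and $\fg$ lies between two positive constants. Moreover
$$|\nabla_wh|\le h\,\big(\Delta+o(1)|\eta|\big),\qquad\text{where}\quad\Delta=\big|PB^{-\top}\eta+\Sigma_{x,r}^{-1}P\xi\big| .$$
By \eqref{linear}, $\Delta\ind_{\cU_n}\to0$ in $\gamma_n$-probability. By \eqref{L2}, the norm of $\Delta$ in $L^2(\Gamma^2_n)$ over $\cU_n\cap\{y\in Y'\}$ is at most $C$. For large $n$, $\phi_0$ vanishes unless $y\in Y'$, and
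$$\phi_0\le\min(\phi,q_n)(y)+(\phi-q_n)_+(y)+o(1).$$
The measure $\min(\phi,q_n)\Gamma^2_n$ is dominated both by $\gamma_n$ and by $\|\phi\|_\infty\Gamma^2_n$. So the integral of $\Delta$ over $\cU_n$ against it tends to $0$. The second term is handled by the Cauchy--Schwarz inequality, since the $y$-marginal of $\Gamma^2_n$ is the volume. Hence $\int\phi_0|\nabla_wh|\dx\lambda\le C\kappa+o(1)$.

Let $\bar h(x,\rho)$ be the mean of $h$ over $B_N$. The Poincar\'e inequality on $B_N$ gives
\begin{equation}\label{poincare}
\int\phi_0\,|h-\bar h|\dx\lambda\le C\kappa+o(1).
\end{equation}
Recall that $\gamma_n=q_n(y)\Gamma^2_n$. Replacing $q_n(y)$ by $\phi_0$ costs at most $\kappa+o(1)$ in total variation. Therefore
\begin{equation}\label{llt}
\big\|\gamma_n|_{\cU_n}-\phi_0\bar h\fg\,\lambda\big\|_{TV}\le C\kappa+o(1).
\end{equation}

\step{III}{integration along the geodesic} For $x\in K$, set
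$$Z(x,w)=\int_{Q(x)}\phi_0h\dx\rho,\qquad\bar Z(x)=\int_{Q(x)}\phi_0\bar h\dx\rho .$$
The $x$-marginal of $\phi_0\bar h\fg\lambda$ lies between $(1-\delta)\bar Z\mu_n$ and $\bar Z\mu_n$. So \eqref{llt} and \eqref{poincare} give, respectively,
$$\int_K|\bar Z-1|\dx\mu_n\le O(\delta)+C\kappa+o(1),\qquad\int_K\int_{B_N}|Z-\bar Z|\dx w\dx\mu_n\le C\kappa+o(1).$$
We integrate $\min(|Z-1|,1)$ against $\phi_0\bar h\fg\lambda$. The set $\{\bar Z>2\}$ has mass at most $2\int_K|\bar Z-1|\dx\mu_n$. On its complement, the $(x,w)$-marginal has density at most $C$ with respect to $\mu_n\otimes\mathrm dw$, and the $x$-marginal is at most $2\mu_n$. Using \eqref{llt} again, we obtain
\begin{equation}\label{Zone}
\int_{\cU_n}\min(|Z-1|,1)\dx\gamma_n\le O(\delta)+C\kappa+o(1).
\end{equation}

\step{IV}{passage to the limit} By \eqref{profile}, we have $Z=e^\Lambda\cI_{\delta,\phi}$ on $\cU_n$, where
$$\cI_{\delta,\phi}(\omega)=\int_{Q(x)}e^{G(\rho-r)}\,\frac{\cJ(x,z_\rho)\,\phi(z_\rho)}{\fg_{x,\rho}(P\xi)}\dx\rho .$$
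By Lemma~\ref{slide}(a), almost surely $G<+\infty$ on $(-r,\infty)$. By monotonicity and dominated convergence, $\cI_{\delta,\phi}$ is then continuous on $\{x\in K\}$ at $\Gamma$-almost every state. Hence \eqref{Zone} gives
$$\int_{\{x\in K,\ \cI_{\delta,\phi}>0\}}\min\big(|e^\Lambda\cI_{\delta,\phi}-1|,1\big)\dx\Gamma\le O(\delta)+C\kappa .$$
Let $\kappa\to0$. By \eqref{disint}, $\cI_{\delta,\phi}\to\cI_{\delta,q}<\infty$ in probability. On $\Omega_\delta$ we have $\cI_{\delta,q}>0$ almost surely, since $G\ge0$ on $(-\infty,0)$ and $\nu_R$ charges every interval $(t-\tau,t)$. Thus
$$\int_{\Omega_\delta}\min\big(|e^\Lambda\cI_{\delta,q}-1|,1\big)\dx\Gamma\le O(\delta).$$
Letting $\delta\to0$ shows first that $\Lambda$ is finite almost surely. Next, we have $\fg_{x,\rho}(\xi)=J(s)\,\fn_{s,s+\rho}(\zeta)$ and $\nu_R=qJ\dx t'$. By monotone convergence, $e^\Lambda\cI_{\delta,q}$ tends to $\int k_\omega(s,t')\dx\nu_R(t')$, which is therefore equal to $1$.
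\end{proof}

\subsection{Identification of the limit}
We now finish the proof of Theorem~\ref{main}. Put
$$\Phi(s')=\Lambda+F(s'-s),\qquad\Psi(t')=G(t'-t).$$
We call {\it label} of the state the quadruple $\ell=(R,\zeta,\Phi,\Psi)$, where $(\Phi,\Psi)$ is taken modulo the addition of opposite constants. A measurable representative is obtained by making $\Phi$ vanish at the first rational, in a fixed enumeration, near which it is finite. The kernel \eqref{kernel} depends only on the label. We denote it by $k_\ell$, and we set $\pi_\ell=k_\ell\,\mu_R\otimes\nu_R$.

\step{I}{the law of $(s,t)$ given the label} Since $\zeta=-A(t)^\top\eta$, the pair $(\ell,t)$ is a function of the variable $D$ of Lemma~\ref{slide}. Since $\zeta=A(s)^\top\xi$, the symmetric statement holds for $(\ell,s)$. Given $\ell$, the lemma says that the laws of $s$ given $t$ and of $t$ given $s$ are the conditional laws of the measure
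$$e^{\Phi(s)+\Psi(t)}\,\cJ(s,t)\,p(R(s))\,q(R(t))\,\ind_{s<t}\dx s\dx t=\fn_{s,t}(\zeta)\,\pi_\ell,$$
restricted to the set where $\Phi$ and $\Psi$ are finite. So the law of $(s,t)$ given $\ell$ has a density with respect to $\fn_{s,t}(\zeta)\pi_\ell$, and this density is both a function of $s$ and a function of $t$.

The measure $\pi_\ell$ is equivalent to the Lebesgue measure on a set $(U\times V)\cap\{s<t\}$. This set is covered by the rectangles $(U\cap(-\infty,\tau))\times(V\cap(\tau,\infty))$ with $\tau$ rational. Any two of these rectangles which have positive measure overlap in positive measure. The density is therefore constant.

\step{II}{the marginals of $\pi_\ell$} Let $I_\ell=(a_\ell,b_\ell)$ be the smallest interval such that $\pi_\ell$ is concentrated on $I_\ell\times I_\ell$. By monotonicity and Lemma~\ref{slide}(a), $\Phi$ and $\Psi$ are finite on $I_\ell$. So $k_\ell(s,t)>0$ for all $s<t$ in $I_\ell$. By minimality of $I_\ell$, the marginals of $\pi_\ell$ are then equivalent to $\mu_R|_{I_\ell}$ and $\nu_R|_{I_\ell}$. By Step~I and Proposition~\ref{rows}, their densities equal $1$. Hence, for almost every label,
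$$\pi_\ell\in\Pi(\mu_R|_{I_\ell},\nu_R|_{I_\ell}),\quad\text{and $\pi_\ell$ has the form \eqref{form} on $I_\ell$.}$$

\step{III}{removing the Gaussian weight} Let $\chi$ be a positive probability density on $\R^{d-1}$. By Proposition~\ref{rigid}, the measure $\chi(\zeta)\,\fn_{s,t}(\zeta)^{-1}\,\Gamma$ is a probability whose $(x,y)$-marginal is still $\gamma$. By Step~I, under this measure the law of $(s,t)$ given $\ell$ is proportional to $\pi_\ell$. So for $m$-a.e.\ ray, the conditional plan $\gamma_R$ of $\gamma$ can be written
$$\gamma_R=\int\pi_\ell\dx\beta_R(\ell)$$
for a positive measure $\beta_R$ on the labels of this ray.

\step{IV}{the intervals $I_\ell$ are maximal} Comparing the first marginals gives
\begin{equation}\label{cover}
\int\ind_{I_\ell}(\tau)\dx\beta_R(\ell)=1\qquad\text{for $\mu_R$-a.e.\ }\tau .
\end{equation}
The plan $\gamma_R$ moves the mass $\cF_R(\tau)$ across $\tau$, while $\pi_\ell$ moves the mass $\ind_{I_\ell}(\tau)\big(\cF_R(\tau)-\cF_R(a_\ell)\big)$. With \eqref{cover}, this yields $\int\ind_{I_\ell}(\tau)\cF_R(a_\ell)\dx\beta_R=0$ for $\mu_R$-a.e.\ $\tau$. Since $\mu_R(I_\ell)>0$, we get $\cF_R(a_\ell)=0$ for almost every label. Then $\cF_R(b_\ell)=0$ as well, because $\mu_R(I_\ell)=\nu_R(I_\ell)$. Moreover $\cF_R>0$ on $I_\ell$, since $\pi_\ell$ moves mass across every point of $I_\ell$.

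Thus $I_\ell$ is a component of $\{\cF_R>0\}$, and by Lemma~\ref{unique} the plan $\pi_\ell$ depends only on this component. Every component is charged by $\mu_R$, so by \eqref{cover} it occurs with total weight $1$. This proves that $\pi_{R,I}$ exists and that $\gamma_R=\sum_I\pi_{R,I}$. Hence $\gamma=\gamma_0$, and Theorem~\ref{main} is proved. \qed

\section{Failure of the selection for singular marginals}\label{SecCounter}

In this section $M=\R^d$ with $d\ge2$, and $k=d-1$. We write $x=(s,z)$ and $y=(t,z')$ in $\R\times\R^k$. To a probability measure $\varrho$ on $[0,1]^k$ we associate
$$\mu=\mathcal L^1|_{[0,1]}\otimes\varrho,\qquad\nu=\mathcal L^1|_{[2,3]}\otimes\varrho,$$
so that $\nu$ is a translate of $\mu$. We denote by $\pi_\eps(\varrho)$ the law of $(s,t)$ under the minimizer $\gamma_\eps$ of \eqref{Jeps}.

Let $\pi^0$ be the Lebesgue measure on $[0,1]\times[2,3]$. Let $\pi^\alpha$ be the plan with the same marginals and with a density of the form $a(s)b(t)(t-s)^\alpha$. These two plans differ, since $(t-s)^\alpha$ is not a product. Theorem~\ref{main}, with $u(x)=s$, shows that
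\begin{equation}\label{aclimit}
\pi_\eps(\varrho)\to\pi^\alpha\quad\text{as }\eps\to0,\qquad\text{whenever $\varrho$ is absolutely continuous.}
\end{equation}

\begin{theorem}\label{counter}
Let $h:(0,\infty)\to[1,\infty)$ be nonincreasing, with $h(r)\to\infty$ as $r\to0$. There is a measure $\varrho$ such that
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $\mu(B_r)\le C\,h(r)\,r^d$ for all balls $B_r$ of radius $r$, with a constant $C$ depending only on $d$;
\item both $\pi^0$ and $\pi^\alpha$ are cluster points of $\pi_\eps(\varrho)$ as $\eps\to0$.
\end{enumerate}
In particular, $\gamma_\eps$ does not converge.
\end{theorem}

The plan $\pi^0$ is the most diffuse one, which is selected on the line \cite{DL}. It appears whenever $\varrho$ looks discrete at the scale $\sqrt\eps$, as the next lemma shows. The competitor in its proof is the block approximation of \cite{CDPS}.

\begin{lemma}\label{cluster}
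Let $\lambda>0$ and $N\ge2$. Assume that $\varrho$ is concentrated on the cubes $Q_i=\lambda i+[0,\lambda/N]^k$, $i\in\mathbb Z^k$, and let $\eps=\lambda^2/N$. Then $\Ent(\pi_\eps(\varrho)|\pi^0)\le\beta(N)$, where $\beta(N)$ depends only on $N$ and $d$ and tends to $0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Put $D=|x-y|-(t-s)$. On the supports we have $c_0|z-z'|^2\le D\le\frac12|z-z'|^2$, with $c_0=(6+\sqrt k)^{-1}$. The integral of $t-s$ is the same for all plans. Let $\varrho_i=\varrho(Q_i)$ and $\mathcal H=-\sum_i\varrho_i\log\varrho_i$, where we keep only the cubes of positive mass. Comparing $\gamma_\eps$ with the plan $\pi^0\otimes\sum_i\varrho_i^{-1}\varrho|_{Q_i}\otimes\varrho|_{Q_i}$, we get
$$\frac1\eps\int D\dx\gamma_\eps+\Ent(\gamma_\eps|\mu\otimes\nu)\le\frac k{2N}+\mathcal H .$$
For a lower bound, we use the inequality $\Ent(\gamma_\eps|\mu\otimes\nu)\ge\int\Theta\dx\gamma_\eps-\log\int e^\Theta\dx(\mu\otimes\nu)$. Given a bounded function $\psi$, we take
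$$\Theta=\psi(s,t)-\frac D\eps-\frac12\log(\varrho_i\varrho_{i'})\qquad\text{for }z\in Q_i,\ z'\in Q_{i'} .$$
The distance between $Q_i$ and $Q_{i'}$ is at least $\lambda|i-i'|/2$, and $\sqrt{\varrho_i\varrho_{i'}}\le(\varrho_i+\varrho_{i'})/2$. Therefore
$$\int e^\Theta\dx(\mu\otimes\nu)\le\int e^\psi\dx\pi^0\;\sum_{l\in\mathbb Z^k}e^{-c_0N|l|^2/4}.$$
The terms $\mathcal H$ cancel between the two bounds, and we are left with
$$\int\psi\dx\pi_\eps(\varrho)-\log\int e^\psi\dx\pi^0\le\frac k{2N}+\log\sum_{l\in\mathbb Z^k}e^{-c_0N|l|^2/4}=:\beta(N).$$
Taking the supremum over $\psi$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
For fixed $\eps$, the map $\varrho\mapsto\pi_\eps(\varrho)$ is narrowly continuous. Indeed, the potentials are $1$-Lipschitz, so a limit of $\eps$-Gibbs plans is an $\eps$-Gibbs plan; see also \cite{GNB}.

We build measures $\varrho^j$ by induction, each of them uniform on a finite union of dyadic cubes. We start from the Lebesgue measure $\varrho^0$ on $[0,1]^k$, and we put $b_j=2^{k(1+\dots+j)}$. Given $\varrho^{j-1}$, use \eqref{aclimit} to choose $\eps'_j<1/j$ such that $W_1(\pi_{\eps_j'}(\varrho^{j-1}),\pi^\alpha)<1/j$. Then choose a negative power of two $\lambda_j$, so small that:
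\begin{itemize}
\item $\varrho^{j-1}$ has constant density on each dyadic cube of side $\lambda_j$, and $\lambda_j\le2^{-j}\lambda_{j-1}$, with $\lambda_0=1$;
\item $h(\lambda_j)\ge b_j$;
\item $W_1(\pi_{\eps_j'}(\varrho),\pi^\alpha)<1/j$ for every $\varrho$ with $W_\infty(\varrho,\varrho^{j-1})\le\sqrt k\,\lambda_j$.
\end{itemize}
Here $W_1$ and $W_\infty$ are the usual Wasserstein distances. We define $\varrho^j$ by moving the mass of each dyadic cube $\lambda_ji+[0,\lambda_j)^k$ uniformly onto its corner $\lambda_ji+[0,2^{-j}\lambda_j)^k$. The density of $\varrho^j$ is at most $b_j$.

All the measures $\varrho^l$ with $l\ge j-1$ give the same mass to each dyadic cube of side $\lambda_j$. So they converge to a measure $\varrho$ with $W_\infty(\varrho,\varrho^{j-1})\le\sqrt k\,\lambda_j$ for all $j$. This gives $\pi_{\eps'_j}(\varrho)\to\pi^\alpha$. Moreover, $\varrho$ is concentrated on the closed corner cubes of every generation. Lemma~\ref{cluster} with $N=2^j$ and $\eps_j=2^{-j}\lambda_j^2$ then gives $\pi_{\eps_j}(\varrho)\to\pi^0$. This proves (b).

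Finally, if $\lambda_{j+1}\le r<\lambda_j$ with $j\ge1$, then
$$\varrho(B_r)\le\varrho^j\big(B_{(1+\sqrt k)r}\big)\le C\,b_j\,r^k\le C\,h(r)\,r^k .$$
For $r\ge\lambda_1$, the same bound follows by comparison with $\varrho^0$. This proves (a).
\end{proof}

The lemma also shows that total variation cannot be replaced by narrow convergence in Theorem~\ref{main}(b). Apply the corner construction once to the Lebesgue measure, with $\lambda\to0$ and $N\to\infty$. The marginals converge narrowly to uniform measures on two cubes, but $\pi_\eps$ tends to $\pi^0$ instead of $\pi^\alpha$ along $\eps=\lambda^2/N$.

\end{document}
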